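# Symmetry of Densest Packings of the Plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two results on densest packings of the plane by congruent copies of a single polygon. The first is that every two-dimensional shift of finite type occurs as the system of densest packings of a convex polygon. In particular there is a convex polygon with no periodic densest packing, and the packing problem for convex polygons is undecidable. The second is that there is a polygon whose densest packing is statistically unique up to reflection and has complete rotational symmetry.

Our subject is the packing of the Euclidean plane by congruent copies of one fixed polygon $K$. Polygons are closed topological disks, and $|\cdot|$ denotes area. Congruences include reflections; those preserving orientation are called direct. The copies of $K$ are called bodies, and a packing is a collection of bodies with pairwise disjoint interiors. Its density is the upper limit of the fraction it covers of a large disk about the origin, and $\delta(K)$ is the supremum of these densities.

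A packing can be altered on a set of density zero without changing its density. So to discuss the symmetry of densest packings one passes to measures, as Radin did for tilings [10] and Bowen and Radin for packings [3]. Let $X(K)$ be the space of all packings, two being close when they nearly agree on a large disk about the origin. It is compact and metrizable. An *invariant measure* is a translation invariant Borel probability measure $m$ on it. The *intensity* $\iota(m)$, the mean number of bodies per unit area, is the integral of a continuous function. Limits of averages of a packing over large disks are invariant measures, and with the ergodic theorem this gives
$$\delta(K)=|K|\max_m\iota(m).$$
The maximizing measures are called *optimal*. The orbit closure of any packing of density $\delta(K)$ carries an optimal measure.

We recall what is known in three cases.

(i) If $K$ is convex and centrally symmetric, some lattice packing is densest (L. Fejes Tóth [6]).

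(ii) For other convex bodies a lattice need not be best, but the known densest packings are still periodic. This is so for the regular pentagon [7] and for every convex polygon that tiles [13].

(iii) Without convexity there may be no periodic densest packing. See Schmitt [15], and the "hat" [16], which tiles only nonperiodically and in finitely many orientations.

In [10, 11] Radin obtained a stronger phenomenon from a large set of prototiles. Their tilings carry only one invariant measure, which is therefore invariant under every rotation. He called this complete rotational symmetry. As far as we know, it has remained open whether a single shape can have this symmetry in its densest packings. It has also remained open whether a convex body in the plane can fail to have a periodic densest packing (see [4, Ch. 1] for background). We show that both can happen.

Single shapes have been used before to imitate many tiles. Demaine et al. [5] store a tile type in the rotation of a many-sided polygon with bumps and dents, and Stade [17] uses one prototile with edge-matching rules. Our first construction shares the idea of [5], but a convex body has no bumps, and the matching is enforced by the case of equality in Fejes Tóth's hexagon bound. In our second construction the tile type is stored in a tiny displacement of the body.

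We now state the results. If $Y$ is a $\mathbb Z^2$ shift of finite type and $\mathbb Z^2$ is identified with a lattice in the plane, the *suspension* $\hat Y$ is the space of all translates of configurations of $Y$ by vectors of $\mathbb R^2$. Its invariant measures correspond bijectively to those of $Y$.

**Theorem 1.** *From any $\mathbb Z^2$ shift of finite type $Y$ one can compute a convex polygon $K$ with rational vertices, and a rational number $d$, such that:*

(a) *$\delta(K)\le d$, with equality if and only if $Y$ is nonempty.*

(b) *If $Y$ is nonempty then, for a suitable lattice, there is a continuous injection $\Phi:\hat Y\to X(K)$ intertwining the translations. The ergodic optimal measures are exactly the measures $L\Phi\nu$, with $L\in O(2)$ and $\nu$ ergodic on $\hat Y$.*

**Corollary.** *There is a convex polygon $K$ such that no packing of density $\delta(K)$ is invariant under a nonzero translation, and whose ergodic optimal measure is unique up to congruence. No algorithm decides, for a rational convex polygon $K$ and a rational $d$, whether $\delta(K)\ge d$.*

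**Theorem 2.** *There is a polygon $K$ with exactly two ergodic optimal measures, which are mirror images of one another. Each is invariant under all rotations, and each is a finite-to-one extension of the pinwheel system.*

We begin the proof of Theorem 1 by producing convex polygons with many prescribed circumscribed hexagons of least area. Let $H^0$ be the regular hexagon, with two vertical sides, circumscribed about the unit circle. Given $n$, let $H_j^0$ be its rotation by $\pi j/3n$, for $1\le j\le n$.

**Lemma 1.** *For each $n$ there is $\epsilon>0$ with the following property. Let $H_1,\dots,H_n$ be hexagons of the same area $A$, the vertices of $H_j$ being within $\epsilon$ of those of $H_j^0$. Let $K=\bigcap_jH_j$. Then:*

(∗) *Every convex polygon with at most six sides which contains $K$ has area at least $A$, with equality only for $H_1,\dots,H_n$.*

*Proof.* It suffices to show that any such polygon $P$ of least area is one of the $H_j$.

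The midpoint of each side of $P$ lies in $K$. Otherwise the side meets $K$ only on one side of its midpoint, and turning it slightly about a point between the midpoint and $K$ reduces the area.

Take a sequence of counterexamples with $\epsilon\to0$. The polygons $P$ contain a fixed disk and have bounded area, so a subsequence converges. The limit has at most six sides, has area at most $|H^0|$, and contains the regular $6n$-gon $K^0=\bigcap H_j^0$. Since it contains the unit disk, it is a regular hexagon circumscribed about that disk. Its points of tangency lie on $\partial K^0$, so it is some $H_j^0$.

The midpoint of a side of $H_j^0$ is interior to every other $H_i^0$. So in a fixed neighborhood of this point $K$ coincides with $H_j$, for small $\epsilon$. The corresponding side of $P$ supports $K$ at its own midpoint, which eventually lies in that neighborhood. It therefore lies along the side of $H_j$. Thus $P=H_j$, a contradiction. ∎

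We always take $\epsilon<10^{-4}/n$. Let $Z$ be the set of packings in which each body $gK$ can be given a cell $gH_j$ in such a way that the cells tile the plane. This set is closed.

**Lemma 2.** *Assume (∗). Every invariant measure satisfies $\iota(m)\le1/A$, with equality if and only if $m(Z)=1$.*

*Proof.* We use the following lemma of Fejes Tóth ([6]; see [9, Ch. 3]). If $N$ convex bodies are packed in a convex hexagon $Q$, they can be enlarged to nonoverlapping convex polygons in $Q$ having at most $6N$ sides in all.

Fix a small $\eta>0$. Call a convex polygon containing $gK$ *good* if it is a hexagon within Hausdorff distance $\eta$ of some $gH_j$, and *bad* otherwise. We claim there is $c=c(\eta)>0$ such that every convex $k$-gon $P\supset gK$ satisfies
$$|P|+\frac{k-6}{8}\ \ge\ \begin{cases}A&\text{if $P$ is good,}\\ A+c&\text{if $P$ is bad.}\end{cases}\tag1$$
For $k=6$ this follows from (∗) and compactness. For $k\ne6$, note that $K$ contains a disk of radius $0.999$, so $|P|\ge0.998\,k\tan(\pi/k)$, while $A<3.466$. Hence the left side exceeds $A+0.02$. (Check $k=3,4,5,7,8$, and use $k\tan(\pi/k)>\pi$ for $k\ge9$.)

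Let $Q$ be a large regular hexagon. Enlarge the $N$ bodies contained in it, and suppose $b$ of the resulting cells are bad. Summing (1) gives
$$|Q|\ge AN+cb.$$
The mean of $N$ is $\iota(m)|Q|+o(|Q|)$, so $\iota(m)\le1/A$. Clearly equality holds if $m(Z)=1$.

Conversely, suppose equality holds. The area $u$ of $Q$ not covered by good cells is at most $|Q|-A(N-b)$. So $b+u\le C_\eta(|Q|-AN)$, and the right side has mean $o(|Q|)$.

Call a packing *$\eta$-fine at $x$* if the bodies within distance $1/\eta$ of $x$ have nonoverlapping good cells which cover, up to area $\eta$, the disk of radius $1/\eta-5$ about $x$. By Fubini's theorem, the points of $Q$ at which this fails lie in a strip along $\partial Q$ together with a set of area at most $C'_\eta(b+u)$.

Any limit of packings that are $\eta$-fine at the origin, with $\eta\to0$, lies in $Z$. So, given an open set $W\supset Z$, we may choose $\eta$ so that all packings $\eta$-fine at the origin lie in $W$. Invariance now gives $(1-m(W))|Q|=o(|Q|)$. Hence $m(W)=1$ for every such $W$, and $m(Z)=1$. ∎

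Next we encode $Y$ by hexagons which are nearly regular and have exactly equal areas. By a standard recoding, $Y$ is defined by a list of allowed $2\times2$ blocks. Replace each symbol by a $3\times3$ square of copies of it, each copy carrying its position in $(\mathbb Z/3)^2$. The new shift is again defined by $2\times2$ blocks, and its suspension differs from the old one only in scale. So we may assume that each symbol carries a position mod 3, which increases by the corresponding unit vector at each step. Let $n$ be the number of allowed blocks; the case $n=0$ is trivial.

Take $h$ near $1/\sqrt3$, and identify $\mathbb Z^2$ with the lattice $\Lambda$ spanned by $u_1=(1,3h)$ and $u_2=(-1,3h)$. Give each symbol $a$ a small real number $t_a$. For $y\in Y$, draw at each site $z$ with symbol $a$ a *stem*, from $z-(t_a,h)$ to $z+(t_a,h)$. Join its top to the bottom of the stem at $z+u_i$ by an *$i$-link*, for $i=1,2$. The result is a deformed honeycomb $T(y)$.

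A cell of $T(y)$ depends only on the block of symbols $S,E,N,W$ on the four stems it meets. Up to translation it is the *prototype* with vertices
$$(t_S,-2h),\quad(1-t_E,-h),\quad(1+t_E,h),\quad(-t_N,2h),\quad(-1+t_W,h),\quad(-1-t_W,-h).$$
We call the origin its center. Its widths at heights $h$ and $-h$ add up to 4. So its area is $A=6h$, whatever the $t_a$ may be.

The *type* of a stem is its symbol $a$. The type of a link is the pair $(a,b)$ of symbols on its lower and upper stems. The squared lengths of these edges are
$$4(h^2+t_a^2)\qquad\text{and}\qquad h^2+(1-t_a-t_b)^2.$$
Because of the positions mod 3, the unordered pair $\{a,b\}$ determines both the order and the index $i$. Different types therefore give different polynomials in the $t_a$. We choose the $t_a$ so that they give different lengths. In particular the $n$ prototypes are pairwise incongruent and have no symmetries.

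**Lemma 3.** *Every tiling by congruent copies of the prototypes is congruent to $T(y)$ for some $y\in Y$.*

*Proof.* All angles are close to $120^\circ$, so the tiling is edge-to-edge, with three tiles at each vertex. Each edge receives a type from its length.

Give a corner of a prototype the *name* $(a,+)$ or $(a,-)$ according as it is the top or the bottom of a stem with symbol $a$. The names and the types are the nodes and edges of a simple bipartite graph. At a vertex of the tiling, any two of the three edges bound a corner. Their types are therefore distinct and share a node, the name of that corner. A bipartite graph has no triangles, so all three corners have the same name. Also the two edges at a corner are always of different kinds, so the three edges are a stem, a 1-link and a 2-link.

Consider two tiles sharing an edge. Direct the edge from its $+$ end to its $-$ end. The corresponding vector is the same in both prototypes, so the linear parts of the two congruences are equal or differ by a reflection. In the latter case both prototypes lie on the same side of this directed edge. Now a prototype has two edges of each kind, and it lies to the left of one and to the right of the other. So the edge occupies the same position in both prototypes. The two other edges at its $+$ end are then of the same kind, which is impossible.

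After a congruence, then, all tiles are translates of prototypes. Move each vertex named $(a,\pm)$ by $\mp(t_a,0)$. This turns the tiling into the undeformed honeycomb, with a symbol on each stem and an allowed block around each cell. ∎

*Proof of Theorem 1.* Let $H_j$ be the $j$th prototype, turned about its center by a rotation $R_j$ of angle close to $\pi j/3n$. We can take $h$, the $t_a$ and the matrices $R_j$ to be rational and to satisfy the hypotheses of Lemma 1. Condition (∗) is decidable by Tarski's theorem, as are our other requirements, so such data can be found by search. Put $K=\bigcap H_j$ and $d=|K|/A$.

By Lemma 3, $Z$ is nonempty exactly when $Y$ is. A nonempty $Z$ carries an invariant measure, so Lemma 2 gives (a).

Define $\Phi$ by placing the appropriate translate of $R_j^{-1}K$ in each cell with the $j$th block. By Lemma 3, $Z$ is the union of the sets $L\Phi(\hat Y)$, $L\in O(2)$.

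A packing in $Z$ determines its cells. Indeed, by (∗) a symmetry of $K$ would permute the $H_j$, so $K$ has none and each body has a well-defined center. The centers form a copy of $\Lambda$. The six shortest vectors of this lattice point along the normals of each cell, with an error much smaller than $\pi/3n$, and this identifies $j$ for each body. The cells in turn determine $L$ and the point of $\hat Y$.

Thus $Z$ is homeomorphic to $O(2)\times\hat Y$, and the first coordinate is translation invariant. Now (b) follows from Lemma 2. ∎

For the Corollary, take for $Y$ Robinson's tilings, which have no periods and are uniquely ergodic [14, 8]. A packing of density $\delta(K)$ with a period would give an optimal measure on packings with that period, whereas no packing in $Z$ has one. The last assertion follows from (a) and Berger's theorem [2] that emptiness of $Y$ is undecidable. The packings $\Phi(\hat Y)$ use only direct copies of $K$, so the Corollary also holds if reflections are forbidden.

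We turn to Theorem 2. Let $\Delta\subset\mathbb C$ be the triangle with vertices $0,2,i$; it has area 1. We count the midpoint of the long leg as a fourth vertex. Then $\Delta$ has four edges $e_1,\dots,e_4$: three *leg edges* of length 1, and the hypotenuse. From now on a *triangle* is a congruent copy $g\Delta$; it determines $g$.

A tiling by triangles is *fitted* if it is edge-to-edge in this sense. In a fitted tiling the triangles pair off along their hypotenuses into *units*, which are rectangles or kites. Conway's inflation rule writes $\Delta=\bigcup_{k=1}^5s_k\Delta$ with similarities $s_k$, and we number them so that $s_1$ is direct. The resulting pinwheel tilings are fitted; their units are the kites and dominoes of [1].

We use the two theorems announced in [10].

(A) [12] Consider an inflation rule with finitely many tile types, which may be distinguished by labels, and finitely many ways for tiles to meet. Suppose that for some $r$ the $r$-fold inflation of each type contains every type. Suppose also that one of these inflations contains two tiles of the same type whose relative rotation is an irrational multiple of $\pi$. Then the associated system is uniquely ergodic.

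(B) [11] There is a uniquely ergodic space $Y_0$ of tilings by marked triangles, with finitely many marks and defined by local rules, for which erasing the marks is a metric conjugacy with the pinwheel system.

Here "defined by local rules" means that the space consists of all tilings whose patches of some fixed radius are directly congruent to members of a finite list. By forbidding some patches of measure zero, we may assume that the tilings in $Y_0$ are fitted, and that any two of their triangles within distance 10 form a pair occurring in pinwheel tilings.

We first refine the marks so that nearby units can be told apart. Given a space $Y$ of fitted marked tilings, a *marked unit* will mean a congruent copy of one occurring in $Y$. Its *type* is its congruence class. A pair of marked units with a common edge is *allowed* if it is congruent to a pair occurring in $Y$.

**Lemma 4.** *There is a uniquely ergodic space $Y$ of fitted marked tilings, invariant under direct congruences and metrically a finite-to-one extension of the pinwheel system, such that:*

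(a) *The fitted marked tilings whose adjacent pairs of units are all allowed form the disjoint union of $Y$ and its mirror image $Y^*$.*

(b) *The two triangles of a marked unit have different marks.*

(c) *The units of an allowed pair have different types. Either unit, together with the type of the other, determines the other.*

*Proof.* Let $R=\mathbb Z[i][1/5]$. Let $\Sigma$ be the group of maps $z\mapsto\alpha z+\beta$ and $z\mapsto\alpha\bar z+\beta$, with $\alpha\in R^\times$ and $\beta\in R$. It contains the $s_k$, and the relative position $g^{-1}g'$ of any two triangles of a fitted tiling.

For a word $w$, let $s_w$ be the corresponding product of the $s_k$. Let $\Gamma$ be generated by the $s_w^{-1}s_{w'}$ with $w,w'$ of equal length. Then $s_k^{-1}\Gamma s_l\subset\Gamma$, and all relative positions in $Y_0$ lie in $\Gamma$.

Write $[g]$ for the reduction of $g\in\Sigma$ modulo a prime $p>5$; it records whether $g$ is direct. Take $p$ so large that reduction is injective on the finitely many relative positions of triangles within distance 10 in $Y_0$. Let $G=[\Gamma]$, a finite group.

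A *labeling* of a tiling gives each triangle $g\Delta$ an element $f\in G$, direct exactly when $g$ is, so that
$$f^{-1}f'=[g^{-1}g']\tag2$$
for adjacent triangles, and hence for all pairs. A labeling is determined by its value on one triangle, which can be any element of the right handedness. Let $Y$ consist of the tilings of $Y_0$ with their labelings.

Then (b) and (c) follow from (2) and the choice of $p$. The space $Y$ is defined by local rules. After including in each mark a large enough surrounding patch, it is defined by its adjacent pairs of units up to direct congruence. In an allowed pair the labels either all have the correct handedness or all have the wrong one. This gives (a).

By (B), it remains to show that the labeled pinwheel tilings are uniquely ergodic. They are the tilings of the inflation rule which gives the $k$th piece of a triangle labeled $f$ the label $[s_1]^{-1}f[s_k]$. We check the hypotheses of (A).

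Let $W_r$ be the set of $[s_w]$ with $w$ of length $r$. Its size is nondecreasing in $r$, hence eventually constant. If $r$ is a large multiple of the order of $[s_1]$, then $1\in W_r$, and so $W_rW_r=W_{2r}=W_r$. Thus $W_r$ is a group. It lies in $G$. It also contains the generators of $G$, as one sees by prefixing both words by a string of 1's. So $W_r=G$, and the $r$-fold inflation of any type contains all types.

Finally, there are words $w,w'$ of equal length, with $s_w$ and $s_{w'}$ direct, whose relative rotation is irrational [10]. The words $w^jw'^{\,N-j}$, $0\le j\le N$, give $N+1$ triangles with pairwise irrational relative rotations. For $N\ge|G|$ two of them have the same label, and such a pair persists under further inflation. ∎

We now encode the marks by displacements. For each type of marked unit choose one of its two triangles as the *leader*. Choose a point $o$ interior to $\Delta$ and fixed by no nontrivial element of $\Sigma$. If a marked unit $x$ has leader $g\Delta$, call $go$ its *pivot*. Let $J_x$ be the velocity field of rotation about the pivot with angular velocity $\det g=\pm1$. We use the following observation repeatedly.

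(P) *A sum $\sum\pm J_x$ over one, two or three distinct marked units of the same type, with relative positions in $\Sigma$, is not zero.*

Indeed the angular velocities can cancel only for an even number of terms, and distinct units of one type have distinct pivots.

For each type $a$ choose real numbers $\alpha_a$ and $\beta_a$, all of them linearly independent over the field generated by the coordinates of $o$. Given a small $\eta>0$, *displace* the triangles of a marked unit $x$ of type $a$ as follows: the leader by $\exp(\eta(\alpha_a+\beta_a)J_x)$, and the other by $\exp(\eta\alpha_aJ_x)$.

Let $g\Delta$ and $g'\Delta$ be nonoverlapping triangles with a common edge. A *joint* for them is defined in one of two ways.

- If the edge is a leg edge, a joint is an allowed pair of marked units, one containing each triangle as a half.
- If the edge is the hypotenuse, a joint is a marking of the unit which the two triangles form.

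We say that the joint *proposes* these marked units. It assigns displacements $\gamma,\gamma'$ to the two triangles. Its *relative position* is $(\gamma g)^{-1}\gamma'g'$, and its *velocity* is the derivative of $\gamma^{-1}\gamma'$ at $\eta=0$. There are finitely many joints up to congruence.

The different joints around a unit might propose different markings for it. The next lemma shows that they must agree if the relative positions close up around each vertex.

**Lemma 5.** (a) *Different joints for the same two triangles have different velocities. The velocity of a joint has nonzero component along the common edge.*

(b) *For all small $\eta$ the following holds. Suppose each triangle $g\Delta$ of a fitted patch is assigned a congruence $\hat g$, and each interior edge a joint, whose relative position is the corresponding $\hat g^{-1}\hat g'$. Then for each unit interior to the patch, the joints on its seven edges all propose one and the same marking of that unit.*

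*Proof.* We use coordinates in which one of the triangles concerned is $\Delta$. Then all the fields $J_x$ have coefficients in the field generated by the coordinates of $o$, and we may compare coefficients of each $\alpha_a$ and $\beta_a$.

(a) Suppose two joints on a leg edge have equal velocities. By Lemma 4(c), the coefficient of each $\alpha_a$ in the difference has at most two terms. By (P), the two joints propose the same units. On the hypotenuse, argue in the same way with $\beta_a$.

In the component of the velocity along the edge, some $\alpha_a$ or $\beta_a$ has coefficient plus or minus the distance from a pivot to the line of the edge. This distance is not zero.

(b) Consider an interior vertex $v$. The product of the relative positions around $v$ is the identity. There are finitely many arrangements of triangles and joints about a vertex. So for small $\eta$ the derivative of this product at $\eta=0$ must vanish. That is, *the velocities of the joints around $v$, crossed counterclockwise, sum to zero.*

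The angles of a unit are among $\pi$, $\pi/2$, $\theta=2\arctan\frac12$ and $\pi-\theta$. Since $\theta/\pi$ is irrational, the last two occur equally often at $v$. So at most four units of the patch meet at $v$, and if there are four, none has angle $\pi$.

Each of these units receives two proposals, from the joints on its two leg edges at $v$. Call it *consistent* if they are the same. Proposals received by different units are different. The coefficient of $\alpha_a$ in our sum is $\sum\pm J_x$, taken over the proposals of type $a$, and the proposals on consistent units cancel.

Suppose an inconsistent unit receives a proposal of type $a$. By (P), at least four proposals of type $a$ lie on inconsistent units. Each joint makes at most one proposal of type $a$. So there are four units at $v$, and each of the four joints makes exactly one such proposal, on an inconsistent unit.

If some unit were consistent, both of its joints would propose a neighbor of type $a$. These two neighbors are different, contrary to Lemma 4(c). So all four units are inconsistent. By (P), the other four proposals then have a common type. By Lemma 4(c), the four joints are congruent copies of a single allowed pair.

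In each copy, $v$ is an end of the segment common to the two proposed units. The angular velocity of the term $\pm J_x$ of type $a$ depends only on which end it is, since a reflection reverses both the direction of crossing and $\det g$. These four angular velocities sum to zero, so both ends occur.

As $v$ is not the midpoint of a long leg, each end of the common segment must therefore be an end of both legs containing that segment. Hence those two legs coincide, and all eight legs at $v$ have the same length. The four units are then kites, and their angles at $v$ are all $\theta$ or all $\pi-\theta$. This is impossible.

Thus every unit is consistent at every interior vertex. Going around an interior unit, we see that its six leg edges propose a single marked unit $x$. This contains both triangles, so it is a marking of the given unit.

It remains to compare $x$ with the marking $x'$ proposed by the hypotenuse. Let $v$ be an end of the hypotenuse, and consider the coefficients of the $\beta_a$ in the sum at $v$. A unit whose hypotenuse does not end at $v$ contributes nothing. Any other unit contributes terms $\pm J_x$ and $\pm J_{x'}$, which cancel if $x=x'$.

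Suppose $N$ units at $v$ have $x\ne x'$. Then $2N$ terms remain, coming from distinct marked units. By Lemma 4(c), the $N$ markings $x$ have different types, since any two of them are adjacent or have a common neighbor. By (P), each of these types occurs at least four times. So $4N\le2N$, and $N=0$. ∎

Next we construct a polygon whose copies can be locked together in exactly the relative positions of the joints.

Choose a point $q_i$ inside each edge $e_i$, and a segment $w_i$ of length $\ell$ pointing out of $\Delta$ from $q_i$. Suppose $\Delta$ and $g\Delta$ have a joint, and $ge_j$ is a common edge. Then $gw_j$ points into $\Delta$; we call it a *slit*, with *mouth* $gq_j$. We choose the $q_i$ generically, then the directions generically and close to the normals, and then $\ell$ small. This arranges the following, the third by Lemma 5(a).

- The slits are pairwise disjoint and meet $\partial\Delta$ only at their mouths. A mouth equals $q_i$ only if $g$ is the reflection in $e_i$.
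- The $w_i$ make four different nonzero unsigned angles with the normals. The direction of no $w_i$ lies in the group generated by the angles of $\Delta$.
- For two different joints of $\Delta$ and $g\Delta$, the difference of the velocities has nonzero component perpendicular to the slit at every point of the slit.

Let $C$ exceed the speed of every point of a triangle under every displacement; it does not depend on the choices just made. The *core* is the set of points of $\Delta$ at distance at least $C\eta$ from $\partial\Delta$.

The *pin* $W_i$ consists of a shaft and a head. The shaft is a rectangle of width $\eta^2/2$ whose axis is $w_i$, prolonged backward by $2C\eta$ so as to enter the core. The *head* is a square of side $\eta^2$, centered at the far end of $w_i$, with two sides parallel to $w_i$.

For each joint of $\Delta$ and $g\Delta$, with relative position $r$, and each common edge $ge_j$, call $rW_j$ a *channel*. We define $K$ by cutting all the channels out of the core, taking the closure, and adding the four pins.

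For small $\eta$, the channels near one slit are separated by distances of order $\eta$, much greater than their widths. So they are disjoint notches in the core.

A channel comes near a pin only when $g$ is the reflection in $e_i$. In that case they could meet only within a fixed multiple of $C\eta$ of the line of $e_i$. By Lemma 5(a) they are offset along that line by a fixed nonzero multiple of $\eta$. So they do not meet, provided the $w_i$ were chosen close enough to the normals. Thus $K$ is a polygon, and it differs from $\Delta$ by area $O(\eta)$.

Given a tiling in $Y\cup Y^*$, replace each triangle $g\Delta$, with displacement $\gamma$, by the body $\gamma gK$. The result is a packing: the displaced cores stay inside their triangles, each pin occupies a channel of the neighboring body, and we have just seen that pins do not meet. This defines a continuous map
$$\Psi:Y\cup Y^*\to X(K),$$
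which commutes with congruences. Its packings have one body per unit area. By Lemma 5(a), the relative positions of neighboring bodies determine their joints. They therefore determine the marks and the undisplaced triangles, so $\Psi$ is injective.

In an arbitrary packing, call a body $B$ *regular* if it comes from a fitted patch of marked units with these properties: all adjacent pairs are allowed, the patch covers everything within distance 20 of $B$, and its displaced bodies all belong to the packing. As before, the mark and the undisplaced triangle $T(B)$ are then determined by the packing. There is no room for further bodies inside the patch. So the triangles $T(B)$ of distinct regular bodies do not overlap.

**Lemma 6.** *There are $c,\rho>0$ such that, for all small $\eta$ and every packing by $K$, an area of at least $c$ is left uncovered within distance $\rho$ of each irregular body.*

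*Proof.* Otherwise there is a sequence of packings, with $\eta\to0$, in which the body $K$ itself is irregular while the uncovered area in every fixed disk tends to zero. Along a subsequence the positions of the bodies converge to those of a tiling by triangles, one of which is $\Delta$.

Any two triangles of this tiling are joined by a chain in which consecutive triangles share a boundary segment. So the directions of all sides lie in the group generated by the angles of $\Delta$, and no side is parallel to $w_i$. An initial piece of $w_i$ therefore lies in the interior of some other triangle $g'\Delta$.

Any interior point of $g'\Delta$ which is not on one of its slits has a neighborhood eventually covered by the corresponding body. Hence that piece of $w_i$ lies along a slit $g'gw_j$ of $g'\Delta$. The point $q_i$ lies on the boundary of $g'\Delta$, so it is the mouth, and $w_i=g'gw_j$.

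The sides of the two triangles through $q_i$ are collinear. Since the angles with the normals are distinct, $j=i$. Since they are nonzero, $g'g$ is the identity. So $g'\Delta$ shares the edge $e_i$ with $\Delta$. The same argument applies to every triangle, and the tiling is fitted.

Far along the sequence, the head of $W_i$ lies well inside the core of the body near $g'\Delta$. It must therefore lie in one of that body's channels. The channel is contained in a strip of width $\eta^2$. A square of side $\eta^2$ in such a strip has two sides along the edges of the strip, so it can only be the head of the channel.

Thus the actual relative position of the two bodies, and that of the joint defining the channel, carry the head of $W_i$ to the same square. Both are close to $g$, so they are equal.

Eventually this holds for all adjacent pairs within distance 50 of the origin. Lemma 5(b) then provides a marking with allowed pairs, whose displaced bodies have the same relative positions as the actual ones. So $K$ is regular, a contradiction. ∎

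*Proof of Theorem 2.* Let $m$ be an invariant measure, and let $\iota_1$ and $\iota_2$ be the intensities of the regular and the irregular bodies. Divide the plane into three parts. The constants below do not depend on $\eta$.

The first part is the union of the triangles $T(B)$ for regular $B$. It has density $\iota_1$.

The second consists of the points of irregular bodies which are not in the first part. Since $|T(B)\setminus B|=O(\eta)$, it has density at least $(1-O(\eta))\iota_2$.

The third is the remainder. By Lemma 6, for small $\eta$ it has area at least $c/2$ within distance $\rho$ of each irregular body. A point lies within distance $\rho$ of at most $M=M(\rho)$ bodies. So this part has density at least $c\iota_2/2M$.

Adding the three, we obtain
$$\iota(m)+\Bigl(\frac{c}{2M}-O(\eta)\Bigr)\iota_2\ \le\ 1.\tag3$$
Fix $\eta$ so small that the bracket is positive. The maximal intensity is then 1, and it is attained on the image of $\Psi$.

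Conversely, let $m$ be optimal. By (3), almost surely every body is regular. Almost surely the packing is nonempty, for otherwise conditioning on this event would give an intensity above 1. The triangles $T(B)$ then tile the plane with allowed pairs, so by Lemma 4(a) the packing lies in $\Psi(Y\cup Y^*)$.

The ergodic optimal measures are therefore the images of the unique invariant measures on $Y$ and $Y^*$. A rotation carries an invariant measure on $Y$ to an invariant measure on $Y$, and so it fixes the unique one. The same holds for $Y^*$. ∎

We close with some comments on the scope of these results.

For the polygon of Theorem 2, every optimal measure is rotation invariant. So in any packing whose density in large disks converges to $\delta(K)$, the orientations of the bodies are uniformly distributed. Moreover the eigenvalues of an ergodic optimal measure form a countable set invariant under rotation, so the only one is 0. Close packing of one rigid shape can thus force a hierarchical structure with no Bragg peaks away from the origin.

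Theorem 1 shows that convexity does not simplify the packing problem. Whatever behavior is found among the invariant measures of two-dimensional systems of finite type is also found, after suspension, among the densest packings of nearly regular convex polygons. By (i), none of it can be forced if the polygon is centrally symmetric.

We have not been able to combine the two theorems. In Theorem 1 the centers of the bodies form a lattice, and the nonperiodic order lies entirely in their orientations. The polygon of Theorem 2 is not convex, and although its packing density can be made arbitrarily close to 1, it does not tile. We do not know whether complete rotational symmetry can be forced by a convex body, or by a single tile.
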